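\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\F}{\mathbb F}
\newcommand{\C}{\mathbb C}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\cB}{\mathcal B}
\newcommand{\cL}{\mathcal L}
\newcommand{\cV}{\mathcal V}

\title{Characteristic polynomials of Frobenius matrices\\ over a fixed finite field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The $2K$-th moment of the characteristic polynomial of a random unitary matrix contains a universal factor $\gamma_K$, which is conjectured to govern the moments of the Riemann zeta-function and of Dirichlet $L$-functions as well. We prove this conjecture for Dirichlet $L$-functions over $\F_q[T]$. It holds for every positive integer $K$, every fixed $q\ge q_0(K)$ and almost every prime modulus, with all lower order terms and a power saving error.

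Furthermore we obtain the moments of all derivatives at the central point, with universal constants given by the sine-kernel. The proof rests on a vanishing theorem for the cohomology of pure braid groups.
\end{abstract}

\section{Introduction}

In the unitary ensembles of random matrix theory, the moments of the characteristic polynomial have a universal form. If $\Theta$ is Haar distributed in $U(N)$, then
\begin{equation}
\langle|\det(1-\Theta)|^{2K}\rangle\sim\gamma_KN^{K^2},\qquad
\gamma_K=\prod_{l=0}^{K-1}\frac{l!}{(K+l)!}.
\end{equation}
Keating and Snaith \cite{KS} conjectured that the $2K$-th moment of the Riemann zeta-function up to height $T$ is asymptotic to $a_K\gamma_K(\log T)^{K^2}$, where $a_K$ is an Euler product. The same is expected of the Dirichlet $L$-functions to a large prime modulus, and the conjecture was extended in \cite{CFKRS} to shifted moments and lower order terms. Br\'ezin and Hikami found the same factor $\gamma_K$ in Hermitian ensembles \cite{BH1}. In their study of edge singularities \cite{BH2} they conjectured that it also enters the moments of the derivatives of the zeta-function.

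The random matrix side is now understood in great detail; see for instance \cite{BWW,CMNN}. On the arithmetic side, for the zeta-function or a single prime modulus, only $K=1$ and $K=2$ are known \cite{Young}. The values $\gamma_3=42/9!$ and $\gamma_4=24024/16!$ have been confirmed after an average over all moduli \cite{CIS,CLMR}.

Over $\F_q[T]$ an $L$-function is the characteristic polynomial of a Frobenius matrix. These matrices become equidistributed when $q\to\infty$ with the degree of the modulus fixed \cite{Katz}, but that limit removes the Euler product and says nothing about a given field. For fixed $q$ and a prime modulus, the fourth moment is known \cite{Tamam,AY}. For characters modulo a power of $T$, Sawin \cite{Sawin} reduced the higher moments to a conjectural vanishing of cohomology. All integer moments, for large fixed $q$, were obtained for the \emph{quadratic} characters by Bergstr\"om, Diaconu, Petersen and Westerland \cite{BDPW} together with Miller, Patzt, Petersen and Randal-Williams \cite{MPPRW}. That family is symplectic, and $\gamma_K$ does not appear in it.

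Here we treat the unitary family of all characters to a prime modulus. Let $Q\in\F_q[T]$ be monic and irreducible of degree $n$. For a character $\chi$ modulo $Q$ put $L(s,\chi)=\sum_f\chi(f)|f|^{-s}$, where $f$ is monic and $|f|=q^{\deg f}$. The arithmetic factor is the exact analogue of that of the zeta-function,
\begin{equation}
a_K=\prod_{P\ \mathrm{prime}}\Big(1-\frac1{|P|}\Big)^{K^2}\sum_{j\ge0}\binom{K+j-1}{j}^2\frac1{|P|^{j}}.
\end{equation}

\begin{theorem}\label{main}
For every integer $K\ge1$ there is $q_0(K)$ such that the following holds for every prime power $q\ge q_0(K)$. For all primes $Q$ of degree $n$, apart from a fraction $O(q^{-n/(90K)})$ of them, and for every $D\ge0$,
\begin{equation}
\frac1{q^n-2}\sum_{\chi\neq1}\big|L^{(D)}(\tfrac12,\chi)\big|^{2K}
=a_K\,\gamma_{K,D}\,n^{K^2}(n\log q)^{2KD}\,\big(1+O(1/n)\big).
\end{equation}
Here $\gamma_{K,0}=\gamma_K$, and $\gamma_{K,D}>0$ is the universal constant \eqref{gammaKD}. The implied constants depend only on $K$, $D$ and $q$.
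\end{theorem}

This follows from Theorem~\ref{shifted}, which gives the full formula of \cite{CFKRS} with a power saving. To our knowledge no case with $K\ge3$ was known for this family at fixed $q$. We do not reach the zeta-function itself, small $q$, non-integer $K$, or the exceptional moduli.

As in \cite{Sawin,BDPW}, we expand the moment in irreducible characters of $U(N)$ and show that the large ones have small averages. We first do this as $q\to\infty$, with a rate $q^{-cn}$ but with no control of the constant. The rate comes from a vanishing theorem for pure braid groups. Its proof is modelled on \cite{MPPRW}, with classical invariant theory in place of arithmetic groups and Borel's theorem; this allows characters of arbitrary order. The rationality of zeta-functions of varieties then gives a constant $C^n$, which is enough for fixed $q$.

\section{Sine-kernel}

We begin with the random matrix formulae that will be needed. For $\Theta\in U(N)$ let $Z(x)=\det(1-x\Theta)$ and $\bar Z(y)=\det(1-y\Theta^{-1})$. We use $2K$ variables $z_i$, and write throughout
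\[
y_i=1/z_i,\qquad x_i=z_{K+i}\qquad(1\le i\le K).
\]
Let $\Delta(z)=\prod_{i<j}(z_i-z_j)$ and $\rho=(2K-1,\dots,1,0)$. For $a\in\mathbb Z^{2K}$ put $s_a(z)=\det(z_i^{a_j+\rho_j})/\Delta(z)$.

Since $z^N\bar Z(1/z)=Z(z)/\det(-\Theta)$, the dual Cauchy identity gives
\begin{equation}\label{cauchy}
\prod_{i=1}^Kz_i^N\bar Z(y_i)Z(x_i)=\sum_{N\ge a_1\ge\dots\ge a_{2K}\ge0}\pm\,\mathrm{tr}\big(\Theta\,|\,V_{\nu(a)}\big)\,s_a(z).
\end{equation}
Here $V_{\nu(a)}$ is the irreducible representation of $\GL_N$ with highest weight $\nu(a)_j=\#\{i:a_i\ge j\}-K$. The entries of $\nu(a)$ lie in $[-K,K]$. Exactly $a_{K+1}$ of them are positive and $N-a_K$ are negative. We call
\begin{equation}
h(a)=\max(a_{K+1},\,N-a_K)
\end{equation}
the height of $a$. Height zero corresponds to the trivial representation.

For partitions $\lambda,\mu$ with at most $K$ parts, let
\[
a(\lambda,\mu)=(N-\mu_K,\dots,N-\mu_1,\lambda_1,\dots,\lambda_K).
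\]
With $a=a(\lambda,\mu)$ one has
\begin{equation}\label{block}
\Delta(z)\,(z_1\cdots z_K)^N\frac{s_\lambda(x)s_\mu(y)}{\prod_{i,j}(1-x_iy_j)}
=\det(z_i^{a_j+\rho_j})_{i,j\le K}\ \det(z_i^{a_j+\rho_j})_{i,j>K}.
\end{equation}
Given a convergent series $\cB(x;y)=\sum b_{\lambda\mu}s_\lambda(x)s_\mu(y)$, the Laplace expansion therefore gives
\begin{equation}\label{recipe}
R_\cB(z):=\sum_{|J|=K}\ \prod_{i\in J}z_i^N\ \frac{\cB(z_{J^c};z_J^{-1})}{\prod_{i\in J,\,j\notin J}(1-z_j/z_i)}
=\sum_{\lambda,\mu}b_{\lambda\mu}\,s_{a(\lambda,\mu)}(z).
\end{equation}
In particular the poles of the individual terms cancel.

The Haar average of \eqref{cauchy} is $R_1$, the case $\cB=1$. By orthogonality and the Cauchy--Binet formula one also has
\[
\Big\langle\prod_{i=1}^KZ(x_i)\bar Z(y_i)\Big\rangle=\frac{\det\big(\sum_{l=0}^{N+K-1}(x_iy_j)^l\big)}{\Delta(x)\Delta(y)}.
\]
For $x_i=e^{-\alpha_i/N}$, $y_i=e^{-\beta_i/N}$ with $\alpha,\beta$ bounded, this equals $N^{K^2}(S(\alpha;\beta)+O(1/N))$, where
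\begin{equation}\label{sine}
S(\alpha;\beta)=\frac{\det\big(\int_0^1e^{-(\alpha_i+\beta_j)u}\,du\big)}{\Delta(\alpha)\Delta(\beta)}.
\end{equation}
For imaginary arguments this is, up to phases, the determinant of the sine-kernel \cite{BH1,BH2}. At the origin it reduces to a Hilbert determinant, and $S(0;0)=\gamma_K$.

\section{Gassner representation}

Let $I$ be a set of $m$ strands, each carrying two roots of unity $t_i,t_i'$. We call $I$ \emph{generic} if none of the following relations holds:
\begin{equation}\label{relations}
\prod_{i\in J}t_i=1,\qquad\prod_{i\in J}t_i'=1,\qquad (t_it_j)^e(t_i't_j')^{e'}=1.
\end{equation}
Here $J\subset I$ is non-empty, $i\ne j$, and $(e,e')\ne(0,0)$ with $|e|,|e'|\le K+4$. Subsets of a generic set are generic. We assume in this section that $I$ is generic.

To each ordering of $I$ attach a copy of $\C^m$, and number the parameters $t_1,\dots,t_m$ in that order. The braid $\sigma_i$ maps this copy to the one in which the strands $i$ and $i+1$ are exchanged, by
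\begin{equation}
e_i\mapsto e_{i+1},\qquad e_{i+1}\mapsto t_ie_i+(1-t_i)e_{i+1},\qquad e_j\mapsto e_j\quad(j\ne i,i+1).
\end{equation}
These maps satisfy the braid relations and preserve the hyperplane $E$ of vectors with coordinate sum zero. The resulting representation $E$ of the pure braid group $P_I$ is the reduced Gassner representation. It is the first homology of a disc punctured at $I$, with coefficients in the rank one local system with monodromies $t_i$ \cite{Birman,DM}. (Other orientation conventions invert the $t_i$ or the $\sigma_i$, which affects nothing below.) The element $\sigma_i^2$ is a complex reflection with eigenvalue $t_it_{i+1}$ on $e_i-e_{i+1}$. We write $E'$ for the same construction with the $t_i'$.

The vector $u$ with coordinates $u_i=(1-t_i)t_{i+1}\cdots t_m$ is preserved by all $\sigma_i$. Its coordinates are non-zero, and their sum is $1-\prod t_i\ne0$. Let $v_i\in E$ be the projection of $e_i$ along $u$. Define $\xi_i\in E^*$ by
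\[
\xi_i(w)=w_i+(1-t_i^{-1})(w_1+\dots+w_{i-1}).
\]
Any $m-1$ of the $v_i$ are independent, and so are $\xi_1,\dots,\xi_{m-1}$. One checks directly that
\begin{equation}\label{shift}
\sigma_iv_i=v_{i+1},\quad\sigma_i\xi_i=\xi_{i+1},\qquad\sigma_jv_i=v_i,\quad\sigma_j\xi_i=\xi_i\quad(j\ne i-1,i).
\end{equation}
If $J$ is a set of consecutive strands, then $E$ is the direct sum of $E_J$ and the span of the $v_i$ with $i\notin J$. The group $P_J$ fixes that span pointwise.

\begin{lemma}\label{dense}
If $m\ge3$, the Zariski closure of $P_I$ in $\GL(E)\times\GL(E')$ contains $\SL(E)\times\SL(E')$.
\end{lemma}

\begin{proof}
Consider first $E$ alone, and let $m=3$. The reflections $\sigma_1^2$ and $\sigma_2^2$ have order greater than $5$. Their eigenlines are spanned by $e_1-e_2,\,v_3$ and by $e_2-e_3,\,v_1$, so they have none in common. Hence they do not lie in a finite subgroup of $\mathrm{PGL}_2$, in a Borel subgroup, or in the normalizer of a torus. They therefore generate a dense subgroup of $\mathrm{PGL}_2$.

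For $m>3$, let $J$ and $J'$ be the first and the last $m-1$ strands. By induction, the Lie algebra $\mathfrak g$ of the closure contains $\mathfrak{sl}(E_J)$ and $\mathfrak{sl}(E_{J'})$. Write $E=E_J\oplus\C v_m$. The two off-diagonal blocks of $\mathfrak{gl}(E)$ are irreducible $P_J$-modules, each of multiplicity one. If $\mathfrak g$ missed one of them, it would preserve $E_J$ or $\C v_m$. But the only proper non-zero subspaces preserved by $\mathfrak{sl}(E_{J'})$ are $E_{J'}$ and $\C v_1$. So $\mathfrak g$ contains both blocks, and hence $\mathfrak{sl}(E)$.

By Goursat's lemma, if the assertion failed then $\mathfrak{sl}(E)$ and $\mathfrak{sl}(E')$ would be isomorphic $P_I$-modules. The eigenvalues of $\sigma_1^2$ would then give $t_1t_2=(t_1't_2')^{\pm1}$, which is excluded.
\end{proof}

Let $W$ be a rational representation of $\GL(E)\times\GL(E')$ whose weights have all their entries in $[-K,K]$. The sum of the corresponding spaces over all orderings of $I$ is the $B_m$-module induced from the $P_I$-module $W$. We call such a $B_m$-module \emph{admissible}.

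Let $J$ be a set of at least three consecutive strands. By Lemma~\ref{dense}, $W$ is semisimple under $P_J$, and each subquotient is a representation of the same kind for $J$. Moreover
\begin{equation}\label{invariants}
W^{P_J}=W^{\GL(E_J)\times\GL(E_J')}.
\end{equation}
Indeed, on the invariants of $\SL\times\SL$ the larger group acts by characters $\det^e\otimes\det^{e'}$ with $|e|,|e'|\le K$. By genericity, only the trivial one is trivial on $P_J$.

For any $B_m$-module $V$ and $0\le d\le m$, let $X_m^d(V)$ be the space of vectors fixed by the braid group of the last $m-d$ strands. Define
\begin{equation}\label{partial}
\partial=\sum_{j=1}^d(-1)^{d-j}\sigma_j\sigma_{j+1}\cdots\sigma_{d-1}\ :\ X_m^{d-1}(V)\to X_m^d(V),
\end{equation}
where the term $j=d$ is the identity. The braid relations give $\partial^2=0$; this is a form of the central stability complex \cite{Patzt}. For $m\ge1$ one has $H^0=H^1=0$, since $\partial$ is an inclusion for $d=1$ and equals $1-\sigma_1$ for $d=2$.

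\begin{lemma}\label{exact}
If $V$ is admissible, $d\ge1$ and $m\ge2d+3$, then $H^d(X_m(V))=0$.
\end{lemma}

\begin{proof}
Let $T(E)$ be the quotient of a tensor space $E^{\otimes f}\otimes E^{*\otimes g}$ by the span of the tensors that contain the identity of $E\otimes E^*$ in some pair of slots. Every irreducible rational representation of $\GL(E)$ is a direct summand of such a quotient \cite{GW}. We may take $W$ irreducible, hence a summand of some $T(E)\otimes T(E')$. By \eqref{invariants}, it suffices to treat this larger space, with invariants of $\GL(E_J)\times\GL(E_J')$ in place of those of $P_J$.

Let $p\le d+1$, and let $J$ be the last $m-p$ strands. We claim that the tensor monomials in $v_1,\dots,v_p$ and $\xi_1,\dots,\xi_p$ form a basis of $T(E)^{\GL(E_J)}$.

Put $U=\mathrm{span}(v_1,\dots,v_p)$. Then $E=U\oplus E_J$, and $\xi_1,\dots,\xi_p$ span the annihilator of $E_J$. By the first fundamental theorem, the invariants are spanned by products of the $v_i$, the $\xi_i$ and copies of $\mathrm{id}_{E_J}$. In the quotient, $\mathrm{id}_{E_J}$ may be replaced by $-\mathrm{id}_U$. So the monomials span.

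Since $2p\le\dim E$, we can choose vectors $\hat v_1,\dots,\hat v_p$ dual to the $\xi_i$ whose span meets $U$ only in zero. We can then choose covectors $\hat\xi_1,\dots,\hat\xi_p$ dual to the $v_i$ and vanishing on all the $\hat v_j$. The monomials in $\hat\xi_i,\hat v_i$ define linear forms on $T(E)$ that are dual to our monomials. This proves the claim.

Thus, for $p\le d+1$, a basis of the term of degree $p$ is given by the following pairs: a word of $p$ distinct letters from $I$, which lists the first $p$ strands, and a monomial for $E$ and $E'$ with indices at most $p$. Call a letter marked if its position occurs in the monomial. By \eqref{shift}, $\partial$ inserts one new unmarked letter in all possible ways, with alternating signs, and the marks move with their letters.

This rule defines a complex in all degrees $0\le p\le m$. Filter it by the position of the last marked letter, taken to be $0$ if there is none. In the graded complex, the monomial and the word up to that letter are fixed. What remains is the augmented cochain complex of injective words on the unused letters. By Farmer's theorem \cite{Farmer}, its cohomology is concentrated on the words that use every letter, that is in degree $p=m$. Since $d<m$, the lemma follows.
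\end{proof}

\section{Vanishing of cohomology}

\begin{theorem}\label{vanishing}
Let $V$ be an admissible $B_n$-module for a generic set of $n$ strands. Let $3\le r\le n$, and suppose that $V^{B_r}=0$. Then
\[
H^i(B_n,V)=0\qquad\text{for}\quad 6i\le n-r.
\]
\end{theorem}

The subgroups $B_r$ on $r$ consecutive strands are all conjugate, so it does not matter which one is used. If $V$ is induced from $W$, then $H^i(B_n,V)=H^i(P_I,W)$ by Shapiro's lemma.

\begin{proof}
We use the complex of De Concini and Salvetti \cite{DS}, which computes $H^*(B_n,V)$ for any module $V$. A cochain is a function $c$ from subsets $J\subset\{1,\dots,n-1\}$ to $V$, graded by $|J|$. The differential is
\begin{equation}\label{salvetti}
(\delta c)(J)=\sum_{s\in J}(-1)^{\#\{j\in J:\,j<s\}}\sum_w(-1)^{l(w)}\,\tilde w\,c(J\setminus s).
\end{equation}
Here $w$ runs over the shortest representatives of $S_J/S_{J\setminus s}$, where $S_J$ is generated by the transpositions $(j,j+1)$ with $j\in J$. The length of $w$ is $l(w)$, and $\tilde w$ is the positive braid that lifts it. A subset $J$ divides the strands into consecutive blocks, with $j$ and $j+1$ in the same block when $j\in J$.

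For $0\le p\le n$, let $Y_p$ be this complex for the group $B_{n-p}$ of the first $n-p$ strands, with coefficients in the vectors fixed by the group $B_p$ of the last $p$ strands. Thus $Y_0$ computes $H^*(B_n,V)$. Let $\iota:Y_{p+1}\to Y_p$ be extension by zero to the sets that contain $n-p-1$, and put $\kappa=\delta\iota-\iota\delta$.

By \eqref{salvetti}, $(\kappa c)(J)$ vanishes unless the last block of $J$ has length $d\ge2$. In that case
\[
(\kappa c)(J)=(-1)^{|J|-1}\,\partial\,c\big(J\setminus\{n-p-1\}\big),
\]
where $\partial$ is the map \eqref{partial} for the last $d+p$ strands. In particular $\kappa\iota=0$.

Give $Y=\bigoplus_{p\le n}Y_p$ the differential $\delta$, and give $Y'=\bigoplus_{p<n}Y_p$ the operator $\delta+\kappa$. Define
\[
\Phi=1-\iota:\ Y\to Y',
\]
where the identity on $Y_n$, and $\iota$ and $\kappa$ on $Y_0$, are read as zero. From $\kappa\iota=0$ we get $(\delta+\kappa)\Phi=\Phi\delta$. The map $\Phi$ is onto, and its kernel is a copy of $V^{B_n}$ in degree zero. Hence $Y'$ is a complex, and the cone of $\Phi$, with $Y'$ shifted up by one, has no cohomology in positive degrees.

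Filter the cone by an integer $m$. On $Y_p\subset Y$ we set $m=p$. On the part of $Y_p\subset Y'$ where the last block has length $d$, we set $m=p+d$. The maps $\iota$ and $\kappa$ preserve $m$, and the identity in $\Phi$ raises it. The terms of $\delta$ preserve $m$, except for the term in $Y'$ that merges the last block with the preceding one, which raises it.

The $m$-th graded piece is therefore, up to signs, the complex \eqref{salvetti} for $B_{n-m}$ with coefficients in $X_m(V)$, formed on the last $m$ strands. For $m=0$ this is $Y_0$. Consequently, if $i\ge1$ and $H^i(B_n,V)\ne0$, then
\begin{equation}\label{ss}
H^j\big(B_{n-m},H^d(X_m(V))\big)\ne0\quad\text{for some } m\ge1 \text{ and } j+d=i+1.
\end{equation}

We now argue by induction on $i$; the case $i=0$ is the hypothesis. Suppose that $1\le i\le(n-r)/6$ and that \eqref{ss} holds. Then $d\ge2$, so $j<i$. Restricted to the last $m$ strands, $V$ is a sum of admissible modules. Lemma~\ref{exact} therefore gives
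\[
m\le2d+2\le6(d-1),\qquad\text{whence}\quad n-m\ge r+6j.
\]
As a $B_{n-m}$-module, $H^d(X_m(V))$ is a subquotient of $V$. It is a sum of admissible modules, one for each choice of the first $n-m$ strands. By semisimplicity it has no $B_r$-invariants. The induction hypothesis contradicts \eqref{ss}.
\end{proof}

\section{Large $q$ results}

In this section $Q$ is any monic squarefree polynomial of degree $n$. A character modulo $Q$ has parity $\epsilon=1$ if it is trivial on $\F_q^\times$, and $\epsilon=0$ otherwise. Fix $\epsilon$ and put $N=n-1-\epsilon$. For $\chi\ne1$ of parity $\epsilon$, Weil's theorem shows that
\begin{equation}
Z_\chi(x)=(1-x/\sqrt q)^{-\epsilon}\sum_f\chi(f)\,(x/\sqrt q)^{\deg f}
\end{equation}
is a polynomial of degree $N$ whose inverse roots have modulus at most one. If $\chi$ is primitive, then $Z_\chi(x)=\det(1-x\Theta_\chi)$ with $\Theta_\chi\in U(N)$.

For $N\ge a_1\ge\dots\ge a_{2K}\ge0$, let $c_a(\chi)$ be the coefficient of $z^{a+\rho}$ in
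\begin{equation}\label{ca}
\Delta(z)\prod_{i=1}^Kz_i^NZ_{\bar\chi}(y_i)Z_\chi(x_i).
\end{equation}
Define
\begin{equation}
W_a(q)=\sum_{Q\ \mathrm{squarefree}}\Big(\sum_\chi c_a(\chi)\Big)^2,\qquad k=\lfloor h(a)/14\rfloor.
\end{equation}
The inner sum runs over the characters $\chi\ne1$ of parity $\epsilon$. It is real, since this set is closed under conjugation.

\begin{proposition}\label{largeq}
One has $W_a(q)\le C(n,K)\,q^{3n-k}$ for all $q$.
\end{proposition}

\begin{proof}
All implied constants in this proof depend only on $n$ and $K$. We have $c_a(\chi)=O(1)$, so we may assume $k\ge1$.

\emph{Parameters.} Order the roots $\theta_1,\dots,\theta_n$ of $Q$, and let $\pi\in S_n$ be the permutation induced by Frobenius. It is enough to fix $\pi$. Then $\theta$ runs over the $\F_q$-points of a twisted form $\mathcal C$ of the space of $n$ distinct ordered points on the line.

The map $f\mapsto(f(\theta_i))_i$ identifies $(\F_q[T]/Q)^\times$ with the $\F_q$-points of a torus that depends only on $\pi$. We thus identify the characters for all $\theta$. By Lang's construction, a character gives a rank one sheaf $\cL$ on the line with the $\theta_i$ removed, whose $L$-function is $L(s,\chi)$. Geometrically, $\cL$ is the tensor product of Kummer sheaves evaluated at $\theta_i-T$.

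The local monodromies $t_i$ of $\cL$ are roots of unity of order prime to $q$, and they determine $\chi$. Along each cycle of $\pi$ they are successive $q$-th powers. Identify these roots of unity with $\bar\F_q^\times$. The pairs $(\chi,\chi')$ then correspond to $\F_q$-points $(t,t')$ of a twisted form of affine space of dimension $2n$.

\emph{Exceptional pairs.} Call a pair exceptional if it satisfies $k$ relations from the list \eqref{relations} with linearly independent exponent vectors. Such pairs lie on $O(1)$ subvarieties of codimension $k$ and bounded degree. There are therefore $O(q^{2n-k})$ of them, and they contribute $O(q^{3n-k})$.

For any other pair, the exponent vectors of the satisfied relations span a space of dimension less than $k$. Choose fewer than $k$ coordinates on which this space projects injectively, and call the corresponding strands special. The set $I$ of the remaining strands is generic. There are at most $q^{2n}$ pairs, so it remains to prove for each non-exceptional one that
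\begin{equation}\label{goal}
\sum_{\theta\in\mathcal C(\F_q)}c_a(\chi)c_a(\chi')=O(q^{n-k}).
\end{equation}

\emph{Sheaves.} Let $k'<k$ be the number of strands with $t_i=1$; all of them are special. Let $j_*\cL$ be the extension of $\cL$ to $\mathbb P^1$. The groups $H^1(\mathbb P^1,j_*\cL)$ form a lisse sheaf $H$ on $\mathcal C$ of rank $N-k'$, which we normalize to have weight zero. If $\Theta$ is its Frobenius, then
\[
Z_\chi(x)=\det(1-x\Theta)\det(1-xA),\qquad Z_{\bar\chi}(y)=\det(1-y\Theta^{-1})\det(1-y\bar A).
\]
Here $A$ is $q^{-1/2}$ times Frobenius on the sum of the stalks of $j_*\cL$ at the $k'$ points with $t_i=1$, and $\bar A$ is its analogue for $\bar\chi$.

Thus the product in \eqref{ca} is the left side of \eqref{cauchy}, in size $N-k'$, times a polynomial of degree at most $k'$ in each $z_i$. Only vectors $a'$ with $a_i-k'\le a_i'\le a_i$ contribute to $c_a(\chi)$. In size $N-k'$ their height is at least $h(a)-k'>13k$.

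It follows that $c_a(\chi)c_a(\chi')$ is a signed sum of $O(1)$ traces of Frobenius on lisse sheaves of weights $\le0$ of the form
\[
\cV=V_\nu(H)\otimes V_{\nu'}(H')\otimes\mathcal K.
\]
Here $\mathcal K$ is a tensor product of exterior powers of the above sums of stalks. The entries of $\nu$ and $\nu'$ lie in $[-K,K]$. The weight $\nu$ has more than $13k$ positive entries or more than $13k$ negative entries.

By the trace formula, Poincar\'e duality and Deligne's theorem \cite{Deligne}, the geometric cohomology group $H^i(\mathcal C,\cV^*)$ contributes at most its dimension times $q^{n-i/2}$. So \eqref{goal} follows if these dimensions are $O(1)$ and vanish for $i<2k$.

These dimensions may be computed over $\C$. Indeed, the Kummer sheaves lift to the Witt vectors of $\bar\F_q$, and with them so does $\cV$. The configuration space has a smooth compactification over $\mathbb Z$ with relative normal crossings boundary. The lifted sheaf is tame along the boundary by Abhyankar's lemma, so its cohomology is the same on all geometric fibres \cite[XIII]{SGA1}. The same comparison is used in \cite{EVW,BDPW}. Over $\C$ the configuration space has the homotopy type of a fixed finite complex, so the dimensions are $O(1)$.

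\emph{Vanishing.} Suppose that $H^i(\mathcal C,\cV^*)\ne0$ for some $i<2k$. Fibre the configuration space over the positions of the special strands. By the Leray spectral sequence, the fibre has non-zero cohomology in some degree at most $i$.

Draw disjoint slits from the special points to infinity, and stratify the fibre by the number $d$ of points on the slits. Each component of the $d$-th stratum has real codimension $d$ and trivial normal bundle. It is the product of a cell with the configuration space of a set $I'\subset I$ of $|I|-d$ points in the slit plane, which is a disc. The Gysin sequences give
\[
H^{i'}(P_{I'},\cV^*)\ne0\qquad\text{for some such } I' \text{ and some } i'\le i-d.
\]

The monodromy of $\cL$ around this disc is non-trivial, by genericity. By Mayer--Vietoris, $H$ is, as a $P_{I'}$-module, the sum of the Gassner representation $E_{I'}$ and a trivial module. The same holds for $H'$. The action on $\mathcal K$ is trivial, because the special points lie outside the disc. Hence $\cV^*$ induces an admissible module.

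Apply Theorem~\ref{vanishing} with $r=|I|-6i$. This is permitted because $14k<n$ gives $r\ge3$, and $6i'\le|I'|-r$. We find a non-zero vector of $\cV^*$ fixed by the pure braid group of some set $J$ of $r$ strands. By \eqref{invariants}, $V_\nu(H)^*$ has a non-zero vector fixed by $\GL(E_J)$.

By the branching rule \cite{GW}, the number of positive entries of $\nu$, and also the number of negative entries, is then at most
\[
\dim H-\dim E_J\le n-r<k+6i<13k.
\]
This contradiction proves \eqref{goal}.
\end{proof}

\section{Finite $q$ results}

The constant in Proposition~\ref{largeq} grows much too fast with $n$. It can be improved because $W_a$ also counts points on varieties with simple equations. From now on $C$ denotes constants that depend only on $K$.

\begin{proposition}\label{finiteq}
One has $W_a(q)\le C^nq^{3n-k}$ for all $q$.
\end{proposition}

\begin{proof}
The coefficient $c_a(\chi)$ is a signed sum of at most $C^n$ terms, each a power of $q^{-1/2}$ times
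\[
\sum\chi(f_1\cdots f_K)\,\bar\chi(g_1\cdots g_K).
\]
Here the $f_i$ and $g_i$ are monic of prescribed degrees less than $n$. The list of terms does not depend on $q$.

Write $f=\prod f_i$ and $g=\prod g_i$. Let $n_0$ be the number of tuples with $fg$ prime to $Q$. Let $n_1$ be the number of these with $f\equiv g\pmod Q$. Let $n_2$ be the number of pairs consisting of such a coprime tuple and $c\in\F_q^\times$ with $f\equiv cg\pmod Q$. By orthogonality, $q-1$ times the sum over $\chi$ of the displayed expression is
\[
(q-1)\varphi(Q)n_1-\varphi(Q)n_2\quad(\epsilon=0),\qquad\varphi(Q)n_2-(q-1)n_0\quad(\epsilon=1).
\]

Each number here counts the solutions of polynomial equations. For a congruence we add its quotient as an unknown, and for a coprimality condition we add an inverse modulo $Q$. In the same way $\varphi(Q)$ counts the solutions of $uv\equiv1\pmod Q$, and $Q$ is squarefree when its derivative is invertible modulo $Q$.

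Thus $(q^l-1)^2W_a(q^l)$ is a signed sum of at most $C^n$ terms $q^{-el/2}\,\#X(\F_{q^l})$. The integers $e$ and the affine varieties $X$ do not depend on $l$. Each $X$ is defined by at most $Cn$ equations of degree at most $C$ in at most $Cn$ unknowns.

By Bombieri's theorem \cite{Bombieri}, the zeta-function of a variety defined by $s$ equations of degree at most $d$ in $v$ unknowns has at most $(4d+9)^{v+s}$ zeros and poles. Therefore
\[
(q^l-1)^2W_a(q^l)=\sum_j m_j\omega_j^l\qquad(l\ge1),
\]
with distinct non-zero numbers $\omega_j$ and non-zero integers $m_j$ such that $\sum|m_j|\le C^n$.

By Proposition~\ref{largeq}, the left side is $O(q^{l(3n+2-k)})$ as $l\to\infty$. The poles of its generating function then satisfy $|\omega_j|\le q^{3n+2-k}$ for every $j$. Taking $l=1$ proves the proposition.
\end{proof}

We now take $Q$ prime, and let $M_Q(z)$ be the average of
\[
\prod_{i=1}^Kz_i^NZ_{\bar\chi}(y_i)Z_\chi(x_i)
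\]
over the characters $\chi\ne1$ of parity $\epsilon$. The conjecture of \cite{CFKRS} predicts that $M_Q$ is close to the function $R_\cB$ of \eqref{recipe}, with
\begin{equation}\label{B}
\cB(x;y)=\frac{\prod_{i,j}(1-x_iy_j)}{\prod_i\big[(1-x_i/\sqrt q)(1-y_i/\sqrt q)\big]^\epsilon}
\sum_{f_1\cdots f_K=g_1\cdots g_K}\ \prod_{i=1}^K\Big(\frac{x_i}{\sqrt q}\Big)^{\deg f_i}\Big(\frac{y_i}{\sqrt q}\Big)^{\deg g_i}.
\end{equation}

Use $1-xy=\prod_P\big(1-(xy)^{\deg P}/|P|\big)$ to write $\cB$ as an Euler product. For $|x_i|,|y_i|\le q^{1/5}$, the factor at $P$ is $1+O(|P|^{-6/5})$. So $\cB$ is analytic and bounded there, and its Schur coefficients satisfy
\begin{equation}\label{decay}
|b_{\lambda\mu}|\le Cq^{-(|\lambda|+|\mu|)/5}.
\end{equation}
At the central point, $\cB(1;1)=a_K(1-q^{-1/2})^{-2K\epsilon}$.

\begin{theorem}\label{shifted}
Let $q\ge q_0(K)$ and $\epsilon\in\{0,1\}$. The average, over all primes $Q$ of degree $n$, of
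\[
\sup_{1/2\le|z_i|\le2}\big|M_Q(z)-R_\cB(z)\big|^2
\]
is $O(q^{-n/(30K)})$. The implied constant depends only on $K$ and $q$.
\end{theorem}

\begin{proof}
All the characters are primitive, so \eqref{cauchy} gives $M_Q=\sum_ac_a(Q)s_a$, where $c_a(Q)$ is the average of $c_a(\chi)$. We compare this with the expansion \eqref{recipe}. On the given domain, $|s_{a(\lambda,\mu)}|\le C^{n+|\lambda|+|\mu|}$. Put $p=\lfloor N/(2K)\rfloor$.

The vectors $a$ of height at most $p$ are exactly the $a(\lambda,\mu)$ with $\lambda_1,\mu_1\le p$. For these, \eqref{block} shows that $c_a(Q)$ is the coefficient of $s_\lambda(x)s_\mu(y)$ in the average of
\[
\prod_{i,j}(1-x_iy_j)\prod_iZ_\chi(x_i)Z_{\bar\chi}(y_i).
\]
This coefficient involves only products $f=\prod f_i$ and $g=\prod g_i$ of degree at most $Kp\le n/2$. For such monic polynomials, $f\equiv cg\pmod Q$ forces $f=g$.

The average of $\chi(f)\bar\chi(g)$ is therefore $1$ if $f=g$, and $O(q^{1-n})$ otherwise. Comparing with \eqref{B}, we get
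\[
|c_a(Q)-b_{\lambda\mu}|\le C^nq^{1-n/2}.
\]
By \eqref{decay}, the remaining terms of $R_\cB$ contribute at most $C^nq^{-p/5}$, provided $q$ is large in terms of $K$.

There remain the terms of $M_Q$ with $h(a)>p$. For these $k\ge n/(28K)-2$. There are at least $q^n/(2n)$ primes of degree $n$, and each has at least $q^{n-1}$ non-principal characters of either parity. The terms of $W_a(q)$ are non-negative, so we may discard the composite moduli. Proposition~\ref{finiteq} then bounds the average of $c_a(Q)^2$ by $C^nq^{4-n/(28K)}$.

The number of vectors $a$ is at most $C^n$. The total mean square error is thus at most $C^nq^{4-n/(28K)}$. It suffices to choose $q_0$ so that $C\le q_0^{1/(28K)-1/(30K)}$.
\end{proof}

By Markov's inequality, for all primes $Q$ apart from a fraction $O(q^{-n/(90K)})$, and for both parities,
\begin{equation}\label{good}
\sup_{1/2\le|z_i|\le2}|M_Q-R_\cB|\le q^{-n/(90K)}.
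\end{equation}
Weyl's dimension formula in \eqref{recipe} shows that $R_\cB(1,\dots,1)$ is a polynomial in $N$ of degree at most $K^2$. So for these moduli, the central moment of each parity is a polynomial in $n$, up to an exponentially small error.

\section{Derivative moments}

We finally deduce Theorem~\ref{main}. Let $Q$ satisfy \eqref{good}, and put $x_i=e^{-\alpha_i/N}$ and $y_i=e^{-\beta_i/N}$.

On the torus $|\alpha_i|=i$, $|\beta_i|=K+i$, the $z_i$ are separated by distances of order $1/N$. Each term of the first sum in \eqref{recipe} is then $O(N^{K^2})$, and its factor $\cB$ equals $\cB(1;1)+O(1/N)$. Hence
\[
M_Q=\cB(1;1)R_1+O(N^{K^2-1}).
\]

We divide by $(z_1\cdots z_K)^N$ and restore the factors $(1-x_i/\sqrt q)^\epsilon(1-y_i/\sqrt q)^\epsilon$. With \eqref{sine}, this gives for either parity
\begin{equation}
\Big\langle\prod_{i=1}^KL\Big(\frac12+\frac{\alpha_i}{N\log q},\chi\Big)L\Big(\frac12+\frac{\beta_i}{N\log q},\bar\chi\Big)\Big\rangle_\chi
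=a_KN^{K^2}\big(S(\alpha;\beta)+O(1/N)\big).
\end{equation}
By Cauchy's formula, we may differentiate this relation $D$ times in each variable at the origin. Since $N=n+O(1)$, we obtain Theorem~\ref{main} with
\begin{equation}\label{gammaKD}
\gamma_{K,D}=\prod_{i=1}^K\partial_{\alpha_i}^D\partial_{\beta_i}^D\ S(\alpha;\beta)\Big|_{\alpha=\beta=0}.
\end{equation}

It remains to check that this constant is positive. By Andr\'eief's identity,
\[
\gamma_{K,D}=\frac1{K!}\int_{[0,1]^K}\Big(\prod_i\partial_{\alpha_i}^D\,\frac{\det(e^{\alpha_iu_j})}{\Delta(\alpha)}\Big|_{\alpha=0}\Big)^2du.
\]
One has
\[
\frac{\det(e^{\alpha_iu_j})}{\Delta(\alpha)}=\Delta(u)\sum_\lambda\frac{s_\lambda(\alpha)s_\lambda(u)}{\prod_i(\lambda_i+K-i)!}.
\]
Schur functions have non-negative coefficients, so the polynomial being squared is not zero. This completes the proof.

For example, $\gamma_{1,D}=1/(2D+1)$ and $\gamma_{2,1}=61/10080$. These agree with the known second and fourth moments of the derivatives of the zeta-function \cite{Ingham,Conrey}. The derivative moments of our $L$-functions are thus universal, as was anticipated in \cite{BH2}. Their constants are those of the unitary group (see \cite{CRS} for $D=1$), and they differ from $\gamma_K$ by a rational factor that depends on $K$ and $D$.

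\end{document}
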